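\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The inhomogeneous Navier--Stokes system with discontinuous viscosity:
critical well-posedness and its sharpness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional inhomogeneous incompressible Navier--Stokes system
when the density is merely bounded and nonnegative and the viscosity has jumps of
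arbitrary size. We prove existence and uniqueness for velocities in the critical
space $\dot B^{1/2}_{2,1}$, locally in time for large velocities and globally for
small ones. The viscosity is only required to be close, at every point and scale, to
a measurable function of one curvilinear coordinate, with summable errors. This
covers touching drops, as well as infinitely many layers of critical regularity.
Summability cannot be relaxed on the Besov scale: for a generic continuous viscosity
in $1+\dot B^{3/p}_{p,r}$ with $r>1$, no nonzero initial momentum gives rise to a
strong solution, even for a short time.
\begin{description}
\item[Keywords] Inhomogeneous Navier--Stokes system; discontinuous viscosity;
critical regularity; Lagrangian coordinates; ill-posedness.
\item[MSC:] 35Q30, 76D03, 76D05
\end{description}
\end{abstract}

\section{Introduction}

An incompressible mixture of viscous fluids filling $\R^3$ is governed by
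\begin{equation}\label{NS}
\left\{\begin{array}{r}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_t\mu+\dv(\mu u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)-\dv(\mu\D(u))+\nabla P=0,\\
\dv u=0,\\
(\rho,\mu,\rho u)_{|t=0}=(\rho_0,\mu_0,\rho_0u_0).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the viscosity $\mu$, the velocity $u$ and the
pressure $P$. We write $Du$ for the Jacobian matrix, $H^s=H+H^T$ for a matrix $H$,
and $\D(u)=(Du)^s$. A viscosity law $\mu=\mu(\rho)$ is the special case
$\mu_0=\mu(\rho_0)$. When the fluids are immiscible, both $\rho$ and $\mu$ are
discontinuous.

Global weak solutions were constructed by Lions \cite{Lions}, who raised the questions
of their uniqueness and of the evolution of patches. For constant viscosity, the
theory in scaling invariant spaces started with Danchin \cite{Dan}. Danchin and Mucha
then allowed small jumps of the density \cite{DM1} and, for smoother velocities,
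arbitrary bounded densities \cite{DM2}. Bounded densities are now known to be
compatible with critical velocities: see Zhang \cite{Zhang} and Danchin and Wang
\cite{DW} for $u_0\in\dot B^{1/2}_{2,1}(\R^3)$, and \cite{SV} for planar patches.

For variable viscosity, the critical theory has required the viscosity to be continuous
or nearly constant. Abidi \cite{Abidi} treated small variations. Burtea \cite{Burtea}
removed the smallness and proved local well-posedness for
$(\rho_0-\bar\rho,u_0)\in\dot B^{3/p}_{p,1}\times\dot B^{3/p-1}_{p,1}$,
$6/5<p<4$. Global results for small velocities and continuous viscosities can be found
in \cite{HLL,NW}. Jumps of the viscosity have mostly been studied in the plane. Small
jumps are treated in \cite{PZ,GG}. Large ones were reached by Liao and Zimmermann
\cite{LZ}, for interfaces of class $W^{2,2+\epsilon}$ and small velocities in
$H^1\cap\dot H^{-1}$. In three dimensions, large jumps are covered by the theory of
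two-phase flows \cite{Den,SSZ}, which needs a regular interface, regular coefficients
on each side, and subcritical velocities. For the present state of the theory of weak
solutions see \cite{PW}.

Our aim is to find out which viscosities are compatible with well-posedness at
critical regularity. We obtain a theory
\begin{itemize}
\item with no regularity assumption on the density, which may vanish;
\item with no restriction on the size of the jumps of the viscosity, on the number of
layers, or on the distance between interfaces;
\item whose hypothesis on the viscosity is scaling invariant, and optimal on the Besov
scale.
\end{itemize}
We always assume that
\begin{equation}\tag{H}\label{H}
\begin{gathered}
0\le\rho_0\le\rho^\star,\qquad 0<\mu_\star\le\mu_0\le\mu^\star,\\
\text{and outside some ball $\rho_0$ is either bounded away from zero or identically zero.}
\end{gathered}
\end{equation}
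We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, and
$\dot H^1=\{v\in L^6:\nabla v\in L^2\}$. With $Q_r=(-r,r)^3$ and $0<R\le\infty$, set
\[
[g]_r=\Big(\frac1{|Q_r|}\int_{Q_r}|g|^2dz\Big)^{1/2},\qquad
\omega(g,r)=\inf_{\bar g=\bar g(z_3)}[g-\bar g]_r,\qquad
\Sigma_R(g)=\sum_{j\in\mathbb Z,\ 2^j\le R}\omega(g,2^j).
\]
An \emph{$L$-chart} is an orientation preserving $L$-bi-Lipschitz map of $\R^3$ onto
itself.

\begin{definition}\label{layered}
The viscosity $\mu_0$ is \emph{layered up to scale $R$}, with constants $(L,K)$, if
for every $x\in\R^3$ there is an $L$-chart $\Phi_x$ such that
\[
\Phi_x(0)=x,\qquad \Sigma_R(\mu_0\circ\Phi_x)+\Sigma_R(D\Phi_x)\le K .
\]
Once the charts are fixed, $\A$ is the space of functions with finite norm
$\|f\|_\A=\|f\|_\infty+\sup_x\Sigma_R(f\circ\Phi_x)$.
\end{definition}

No compatibility is asked between the charts at different points. We check in the
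Appendix that the following viscosities are layered. Here $1\le p<\infty$.
\begin{itemize}
\item[(a)] Dini continuous ones, with $R=1$, and those for which $\mu_0$ minus a
constant lies in $\dot B^{3/p}_{p,1}$, with $R=\infty$.
\item[(b)] $\mu_0=m(x_3-\phi(x_1,x_2))$, where $m$ is \emph{any} measurable function
with values in $[\mu_\star,\mu^\star]$ and $\nabla\phi\in\dot B^{2/p}_{p,1}(\R^2)$ has
any size. Here $R=\infty$, and $(L,K)$ do not depend on $m$.
\item[(c)] Those which are constant on each of finitely many disjoint bounded
$C^{1,\gamma}$ domains, and on the complement of their union. The domains may touch,
and $R=\infty$.
\end{itemize}

\begin{definition}\label{strong}
Let $u\in L^4(0,T;\dot H^1)$ be divergence free with $\nabla u\in L^1(0,T;L^\infty)$.
Let $X$ be its flow, and set $v(t,y)=u(t,X(t,y))$ and
$(\rho,\mu,\dot u)=(\rho_0,\mu_0,\partial_tv)\circ X^{-1}$. We call $u$ a
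\emph{strong solution} of \eqref{NS} on $[0,T]$ if
\begin{equation}\label{class}
\partial_tv\in L^2_{loc}((0,T];\dot H^1),\qquad
\sqrt{\rho_0}\,\partial_tv\in L^1(0,T;L^2),\qquad
\lim_{t\to0}\|\sqrt{\rho_0}(v(t)-u_0)\|_2=0,
\end{equation}
and if $\rho\dot u-\dv(\mu\D(u))+\nabla P=0$ for almost every $t$, with
$P(t)\in L^2+L^6$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{H} and let $\mu_0$ be layered up to scale $R$. There are constants
$\varepsilon_0,C>0$, depending only on $\rho^\star,\mu_\star,\mu^\star,L,K$, with the
following property. Let $u_0\in\dot B^{1/2}_{2,1}$ be divergence free, and let
$T\le R^2$ be a finite positive time such that
\[
\varepsilon(T):=\sum_j\min\big(1,2^{j/2}T^{1/4}\big)\,2^{j/2}\|\dot\Delta_ju_0\|_2
\le\varepsilon_0 .
\]
Then \eqref{NS} has a unique strong solution on $[0,T]$, and
\begin{equation}\label{mainest}
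\sup_{0<t\le T}t^{1/4}\|\nabla u(t)\|_2+\int_0^T\|(Dv,P\circ X)\|_\A\,dt
\le C\varepsilon(T).
\end{equation}
In particular there is a local solution for every $u_0$, and it is global if $R=\infty$
and $\|u_0\|_{\dot B^{1/2}_{2,1}}\le\varepsilon_0$. Moreover:
\begin{enumerate}
\item $\mu(t)$ is layered up to scale $R$, uniformly in $t$;
\item if $\inf\rho_0>0$, then $u\in\mathcal C([0,T];\dot B^{1/2}_{2,1})$;
\item the solutions issued from two such velocities satisfy
$\|\nabla(v_1-v_2)\|_{L^2_T(L^2)}\le C\|\sqrt{\rho_0}(u_{0,1}-u_{0,2})\|_2$.
\end{enumerate}
\end{theorem}

To our knowledge, this is the first well-posedness result at critical regularity that
allows large jumps of the viscosity. Example (c) is the three-dimensional patch problem
with arbitrary densities and viscosities. For small critical velocities it has a unique
global solution, whose flow is bi-Lipschitz uniformly in time.

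The second result says that the $\ell^1$ summation, in Definition \ref{layered} as in
\cite{Burtea}, is necessary in a strong sense.

\begin{theorem}\label{ill}
Let $1\le p<\infty$ and $1<r<\infty$. Let $\mathcal B$ be the closure of
$\mathcal C_c^\infty$ in $L^\infty\cap\dot B^{3/p}_{p,r}$, and
$\mathcal U=\{m\in\mathcal B:\|m\|_\infty<1/2\}$. For $m$ in a dense $G_\delta$ subset
of $\mathcal U$, the following holds with $\mu_0=1+m$. For every $\rho_0$ satisfying
\eqref{H}, every $u_0$ with $\rho_0u_0\neq0$ and every $T>0$, System \eqref{NS} has no
strong solution on $[0,T]$.
\end{theorem}

Consider a smooth positive law $\mu(\rho)$ with $\mu'(\bar\rho)\ne0$ for some
$\bar\rho>0$, normalized by $\mu(\bar\rho)=1$. Taking $\rho_0=\mu^{-1}(1+m)$ with $m$
small, we obtain continuous densities, arbitrarily close to $\bar\rho$ in
$L^\infty\cap\dot B^{3/p}_{p,r}$, for which only $u_0=0$ produces a strong solution.
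For $r=1$, Theorem \ref{main} produces one for every $u_0\in\dot B^{1/2}_{2,1}$.

\begin{remark}
We do not address global regularity for large velocities, nor interfaces with corners
or triple junctions. Our velocities are measured in $L^2$-based spaces, so Theorem
\ref{main} does not contain the range $p>2$ for $u_0$ in \cite{Burtea}. Theorem
\ref{ill} concerns strong solutions and does not conflict with the existence of weak
ones.
\end{remark}

As in \cite{DM1,Burtea}, we work in Lagrangian coordinates, where $\rho_0$ and $\mu_0$
are frozen. The difficulty is that $DX$ enters the coefficients and is itself
discontinuous. We therefore need a Lipschitz estimate for the Stokes system whose
conclusion has exactly the strength of its hypothesis.

\begin{theorem}\label{stokes}
Let $\mu_\star\le\mu\le\mu^\star$, and let $\Psi$ be an $L$-chart with
$\Sigma_R(\mu\circ\Psi)+\Sigma_R(D\Psi)\le K$. Suppose that $u\in\dot H^1$,
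$P\in L^2+L^6$ and $f\in L^2\cap L^6$ satisfy
\begin{equation}\label{St}
-\dv(\mu\D(u))+\nabla P=f,\qquad\dv u=0 .
\end{equation}
Then $W=(Du,P)\circ\Psi$ satisfies, for every finite $0<\lambda\le R$,
\[
\sup_{r>0}[W]_r+\Sigma_\infty(W)\le
C\big(\lambda^{-3/2}\|\nabla u\|_2+\lambda^{-1/2}\|f\|_2+\lambda^{1/2}\|f\|_6\big),
\qquad C=C(\mu_\star,\mu^\star,L,K).
\]
\end{theorem}

Lipschitz bounds for laminated media go back to \cite{CKV,LV}. For Stokes systems they
are due to Dong and Kim \cite{DK}, Choi and Dong \cite{CD}, and Choi, Dong and Xu
\cite{CDX}. We borrow from these works the idea of estimating the tangential
derivatives together with the normal stress. The two features that we add are that the
chart may be as rough as the viscosity, and that the sum $\Sigma$ is recovered without
loss.

Section \ref{S2} proves Theorem \ref{stokes}. Section \ref{S3} proves Theorem
\ref{main}. There we use time-weighted estimates in the manner of Hoff \cite{Hoff} and
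the dyadic splitting of the initial velocity of \cite{Zhang}. Section \ref{S4} proves
Theorem \ref{ill}. Its mechanism, the accumulation of a singular integral over many
scales, also lies behind the known examples of non-Lipschitz solutions to elliptic
equations with continuous coefficients \cite{JMV}. The Appendix verifies the examples.

\section{The Stokes system with layered coefficients}\label{S2}

\subsection{A first order formulation}

For $\nu>0$ and a matrix $F$ with $\det F>0$, let $\cof F=(\det F)F^{-T}$ and consider
the nine-dimensional space
\[
\mathcal L(\nu,F)=\big\{\big(HF,\ (\nu H^s-pI)\cof F\big):\ \tr H=0,\ p\in\R\big\}.
\]
The map $\pi(G,S)=(Ge_1,Ge_2,Se_3)$ is an isomorphism from $\mathcal L(\nu,F)$ onto
$\R^9$. Indeed, $Ge_1=Ge_2=0$ forces $H=a\otimes n$ with $n=F^{-T}e_3$ and $a\cdot n=0$.
Then $Se_3=(\det F)(\nu|n|^2a-pn)$, which vanishes only if $a=0$ and $p=0$. Hence every
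$Z\in\mathcal L(\nu,F)$ satisfies
\[
Z=M(\nu,F)\,\pi Z,\qquad (H,p)=M'(\nu,F)\,\pi Z,
\]
where $M$ and $M'$ are smooth, and therefore Lipschitz on compact sets.

Given a function $\mu_\star\le\nu\le\mu^\star$ and an $L$-chart $\Psi$, we consider the
following system for a pair $Z=(Dv,S)\in L^2_{loc}$ whose first component is a gradient:
\begin{equation}\label{FO}
Z-e\in\mathcal L(\nu,D\Psi)\ \text{ a.e.},\qquad-\dv S=g .
\end{equation}
We call it \emph{homogeneous} when $e=0$ and $g=0$. If $(u,P)$ solves \eqref{St}, a
change of variables in the weak formulation shows that
\begin{equation}\label{piola}
v=u\circ\Psi,\qquad S=\big((\mu\D(u)-PI)\circ\Psi\big)\cof D\Psi
\end{equation}
solve \eqref{FO} with $\nu=\mu\circ\Psi$, $e=0$ and $g=(\det D\Psi)f\circ\Psi$.

Let $\Pi$ be the orthogonal projector of $L^2$ onto
$\{\D(u):u\in\dot H^1,\ \dv u=0\}$. It is a Fourier multiplier, smooth and homogeneous
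of degree zero.

\subsection{Some preliminary results}

In this subsection the constants depend only on $\mu_\star,\mu^\star,L$.

\begin{lemma}\label{L2}
For $e\in L^2$ and $g\in\dot H^{-1}$, System \eqref{FO} has a unique solution
$Z\in L^2(\R^3)$, and $\|Z\|_2\le C(\|e\|_2+\|g\|_{\dot H^{-1}})$. Moreover, there is
$q\in(2,6]$ such that every homogeneous solution in $Q_1$ satisfies
$\|Z\|_{L^q(Q_{1/2})}\le C\|Z\|_{L^2(Q_1)}$.
\end{lemma}

\begin{proof}
This is the argument of Meyers \cite{Meyers}. Subtracting $-D\Delta^{-1}g$ from $S$
reduces to $g=0$. The change of variables \eqref{piola} then reduces to
$\Psi=\mathrm{Id}$. Subtracting a gradient field from $v$ leaves a divergence free
unknown $u$.

The gradient of a field is obtained from its symmetric part by a multiplier of degree
zero. So the equation takes the form $\Pi(\nu\D(u))=\Pi H$, with
$\|H\|_s\le C_s\|e\|_s$ for $1<s<\infty$. Equivalently,
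\[
\D(u)=\Pi\big((1-\nu/\mu^\star)\D(u)\big)+\Pi H/\mu^\star .
\]
The Neumann series converges in $L^2$. By the Riesz--Thorin theorem it also converges
in $L^q$ for some $q\in(2,6]$. The pressure is recovered by Riesz transforms. This
proves the first assertion, and also $\|Z\|_q\le C\|e\|_q$ when $g=0$ and
$e\in L^2\cap L^q$.

Now let $Z$ be homogeneous in $Q_1$, normalize $v$ to have mean zero, and let
$\eta\in\mathcal C_c^\infty(Q_1)$ equal $1$ on $Q_{1/2}$. Then
\begin{equation}\label{cut}
(D(\eta v),\eta S)\ \text{ solves \eqref{FO} with }\
e=(v\otimes\nabla\eta,0),\quad g=-S\nabla\eta .
\end{equation}
Both $e$ and $D\Delta^{-1}g$ are bounded in $L^2\cap L^6$ by $C\|Z\|_{L^2(Q_1)}$, and
the second assertion follows.
\end{proof}

\begin{lemma}\label{exact}
Suppose that $\nu$ and $D\Psi$ depend only on $z_3$. For every $c\in\R^9$, the pair
$M(\nu,D\Psi)c$ is a homogeneous solution. Every homogeneous solution $Z$ in $Q_{1/2}$
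satisfies $\|\nabla\pi Z\|_{L^\infty(Q_{1/4})}\le C\|Z\|_{L^2(Q_{1/2})}$.
\end{lemma}

\begin{proof}
The pair $Mc=(G,S)$ depends only on $z_3$, and $Ge_1,Ge_2,Se_3$ are constant. Hence $G$
is a gradient and $\dv S=0$.

For the estimate, note that horizontal translations preserve the system. Apply Lemma
\ref{L2} to the horizontal difference quotients of a localized solution as in
\eqref{cut}. This bounds the horizontal derivatives $\nabla'Z$ in $L^2$ on a smaller
cube. They are again homogeneous solutions, so all horizontal derivatives of $Z$ are
bounded in $L^2$ in the interior. Next, $U=\pi Z$ satisfies
\[
\partial_3U=(\partial_1\partial_3v,\ \partial_2\partial_3v,\
-\partial_1Se_1-\partial_2Se_2),
\]
so that $|\partial_3U|\le C|\nabla'Z|$, and likewise for horizontal derivatives of $U$.
The embedding $H^1_{z_3}(H^2_{z'})\subset L^\infty$ now bounds $\nabla'U$ in
$L^\infty(Q_{1/4})$. Finally $|\partial_3U|\le C|\nabla'Z|=C|M\nabla'U|$.
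\end{proof}

Set $\beta(r)=\omega(\nu,r)+\omega(D\Psi,r)$, and note that $\beta\le C$.

\begin{lemma}\label{approx}
There are a function $\mu_\star\le\bar\nu\le\mu^\star$ and a $C$-chart $\bar\Psi$ such
that $\bar\nu$ and $D\bar\Psi$ depend only on $z_3$, and
$[\nu-\bar\nu]_1+[D\Psi-D\bar\Psi]_1\le C\beta(1)$.
\end{lemma}

\begin{proof}
Write $\beta=\beta(1)$. For $|z_3|<1$ let $\bar\nu(z_3)$ and $b(z_3)$ be the averages of
$\nu$ and $\partial_3\Psi$ over $z'\in(-1,1)^2$. Extend $\bar\nu$ by $\mu_\star$. If
$\beta$ is not small we may take $\bar\Psi=\mathrm{Id}$, so assume that it is small.

Fix $\eta\in\mathcal C_c^\infty((-1,1)^2)$ with integral $1$, and set
$l_i(z_3)=\int\eta\,\partial_i\Psi\,dz'$ for $i=1,2$. Then
$[\partial_i\Psi-l_i]_1\le C\beta$. Also
$l_i'=-\int\partial_i\eta\,(\partial_3\Psi-b)\,dz'$ has norm at most $C\beta$ in
$L^2(-1,1)$. Therefore the matrix $\tilde F(z_3)$ with columns $l_1(0),l_2(0),b(z_3)$
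satisfies $[D\Psi-\tilde F]_1\le C\beta$.

Since $\det D\Psi\ge L^{-3}$, the set of $z_3\in(-1,1)$ where
$\det\tilde F<L^{-3}/2$ has measure at most $C\beta^2$. On this set, and for
$|z_3|\ge1$, replace $b$ by one of its values at which $\det\tilde F\ge L^{-3}/2$. Then
$\bar\Psi(z)=z_1l_1(0)+z_2l_2(0)+\int_0^{z_3}b$ has the required properties.
\end{proof}

\begin{proposition}\label{decay}
There is a dyadic number $\theta\le1/4$ with the following property. Let $Z$ solve
\eqref{FO} with $e=0$. Let $c(r)$ be the mean of $U=\pi Z$ on $Q_r$, and
$E(r)=[U-c(r)]_r$. Then
\[
E(\theta r)\le\tfrac12E(r)+C\beta(r)\big(E(r)+|c(r)|\big)+Cr[g]_r .
\]
\end{proposition}

\begin{proof}
By scaling we take $r=1$, and we omit the argument $r$. Set $M=M(\nu,D\Psi)$ and
$\bar M=M(\bar\nu,D\bar\Psi)$. These matrices are bounded, and $[M-\bar M]_1\le C\beta$
by Lemma \ref{approx}. We call \emph{true} and \emph{layered} the systems \eqref{FO}
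with coefficients $(\nu,\Psi)$ and $(\bar\nu,\bar\Psi)$. Put
$\mathcal N=E+\beta|c|+[g]_1$.

We have $Z-\bar Mc=M(U-c)+(M-\bar M)c$. By Lemma \ref{exact}, $Z-\bar Mc$ thus solves
the true system with $e=(M-\bar M)c$ and the same $g$. Let $Z_1$ solve the true system
in $\R^3$ with these data restricted to $Q_1$. Then $\|Z_1\|_2\le C(\beta|c|+[g]_1)$,
and $Z_2=Z-\bar Mc-Z_1$ is a homogeneous solution of the true system in $Q_1$. Lemma
\ref{L2} gives $\|Z_2\|_{L^q(Q_{1/2})}\le C\mathcal N$.

The pair $Z_2$ also solves the layered system with $e=(M-\bar M)\pi Z_2$ and $g=0$. Let
$Z_3$ solve the layered system in $\R^3$ with these data restricted to $Q_{1/2}$. By
H\"older's inequality, $\|Z_3\|_2\le C\beta^{1-2/q}\mathcal N$. The difference
$Z_4=Z_2-Z_3$ is a homogeneous solution of the layered system in $Q_{1/2}$. So $\pi Z_4$
is $C\mathcal N$-Lipschitz on $Q_{1/4}$.

Since $U-c=\pi(Z_1+Z_3+Z_4)$, we obtain for $\theta\le1/4$
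\[
E(\theta)\le C\theta\mathcal N
+C\theta^{-3/2}\big(\beta^{1-2/q}\mathcal N+\beta|c|+[g]_1\big).
\]
Fix $\theta$ with $C\theta\le1/4$, and use
$C\theta^{-3/2}\beta^{1-2/q}\le\frac14+C'\beta$.
\end{proof}

\subsection{The proof of Theorem \ref{stokes}}

The pressure is $P=P_1+P_2$, where
\begin{equation}\label{pressure}
P_1=\Delta^{-1}\dv\dv(\mu\D(u)),\qquad P_2=\Delta^{-1}\dv f .
\end{equation}
Hence $\|P_1\|_2\le C\|\nabla u\|_2$ and $\|P_2\|_6\le C\|\nabla P_2\|_2\le C\|f\|_2$.
It follows that
\begin{equation}\label{large}
[W]_r\le C\big(r^{-3/2}\|\nabla u\|_2+r^{-1/2}\|f\|_2\big),
\end{equation}
which takes care of the scales $r>\lambda/2$.

Let $r_0\in(\lambda/2,\lambda]$ be dyadic and $r_k=\theta^kr_0$. Apply Proposition
\ref{decay} to the pair \eqref{piola}, and write $E_k,c_k,\beta_k$ for the values at
$r_k$. We have $r_k[g]_{r_k}\le Cr_k^{1/2}\|f\|_6$, and $|c_{k+1}-c_k|\le C_1E_k$ with
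$C_1=\theta^{-3/2}$. Therefore $Y_k=|c_k|+4C_1E_k$ satisfies
\[
Y_{k+1}+C_1E_k\le(1+C\beta_k)Y_k+Cr_k^{1/2}\|f\|_6 .
\]
As $\sum\beta_k\le K$, this yields
\[
\sup_kY_k+\sum_kE_k\le Ce^{CK}\big(Y_0+\lambda^{1/2}\|f\|_6\big),
\]
and $Y_0\le C[W]_{r_0}$ is bounded by \eqref{large}.

Finally, $W=M'(\nu,D\Psi)U$ gives $[W]_{r_k}\le CY_k$. Comparing $W$ with
$M'(\bar\nu,D\bar\Psi)c_k$, where $\bar\nu,\bar\Psi$ are given by Lemma \ref{approx} at
scale $r_k$, we get $\omega(W,r_k)\le C(E_k+\beta_k|c_k|)$. For $r_{k+1}\le r\le r_k$,
the quantities $[W]_r$ and $\omega(W,r)$ are at most $\theta^{-3/2}$ times their values
at $r_k$. Summing over $k$ completes the proof. \qed

\subsection{The estimate in Lagrangian coordinates}

From now on $\mu_0$ is layered up to scale $R$, and the constants may depend on
$\rho^\star,\mu_\star,\mu^\star,L,K$. The infimum defining $\omega$ is attained by the
horizontal average. Hence
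$\omega(fg,r)\le\|f\|_\infty\omega(g,r)+\|g\|_\infty\omega(f,r)$, and $\A$ is an
algebra. Its norm is lower semicontinuous under convergence in $L^2_{loc}$.

For $F=DX$ with $\|F-I\|_\infty\le1/2$, define
\[
V_F=\{v\in\dot H^1:\cof F:Dv=0\},\qquad
a_F(v,\phi)=\frac12\int\mu_0\,(DvF^{-1})^s:(D\phi F^{-1})^s\det F\,dy .
\]
A field $v$ belongs to $V_F$ exactly when $v\circ X^{-1}$ is divergence free. By Korn's
inequality, $a_F(v,v)$ is comparable to $\|\nabla v\|_2^2$.

\begin{proposition}\label{lag}
Assume $\|F-I\|_\A\le1/2$. Let $v\in V_F$ and $f\in L^2\cap L^6$ satisfy
$a_F(v,\phi)=\int f\cdot\phi$ for all $\phi\in V_F\cap L^2$. Then there is
$p\in L^2+L^6$ such that
\begin{equation}\label{withp}
a_F(v,\phi)-\int f\cdot\phi=\int p\,\cof F:D\phi
\qquad\text{whenever }\phi\in H^1,\ \cof F:D\phi\in L^1 .
\end{equation}
For every finite $0<\lambda\le R$,
\[
\|(Dv,p)\|_\A\le
C\big(\lambda^{-3/2}\|\nabla v\|_2+\lambda^{-1/2}\|f\|_2+\lambda^{1/2}\|f\|_6\big).
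\]
\end{proposition}

\begin{proof}
The field $u=v\circ X^{-1}$ solves \eqref{St} with viscosity $\mu_0\circ X^{-1}$, force
$(f/\det F)\circ X^{-1}$ and the pressure \eqref{pressure}. Set $p=P\circ X$. Then
\eqref{withp} is the weak form of \eqref{St}. The integral involving $P_2\in\dot H^1$
converges because $\cof F:D\phi\in L^{6/5}$.

For each $x$, the chart $\Psi=X\circ\Phi_x$ has differential $(F\circ\Phi_x)D\Phi_x$,
so that $\Sigma_R(D\Psi)\le C$. Theorem \ref{stokes} applies with constants independent
of $x$. Together with Lebesgue's differentiation theorem, it bounds $(Du,P)\circ X$ in
$\A$. It remains to write $Dv=(Du\circ X)F$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S3}

Given a field $b(t,y)$, set $X=\mathrm{Id}+\int_0^tb$ and $F=DX$. We look for $v$
satisfying \eqref{class} and, for almost every $t$,
\begin{equation}\label{lin}
v(t)\in V_{F(t)},\qquad
\int\rho_0\,\partial_tv\cdot\phi+a_{F(t)}(v,\phi)=0
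\quad\text{for all }\phi\in V_{F(t)}\cap L^2 .
\end{equation}
Strong solutions correspond to $b=v$.

By \eqref{H}, the identity \eqref{lin} extends to all $\phi\in V_F$ with
$\sqrt{\rho_0}\phi\in L^2$. Indeed, either such fields belong to $L^2$, or $\rho_0$ has
compact support and we use the density of $V_F\cap L^2$ in $V_F$.

\subsection{The functional setting}

Write $\varepsilon=\varepsilon(T)$, $I_t=(t/2,t)$ and
\[
N(t)=\sum_j\min(2^j,t^{-1/2})\|\dot\Delta_ju_0\|_2 .
\]
This function is nonincreasing, $N(t/2)\le\sqrt2N(t)$, and
$\int_0^Tt^{-3/4}N\,dt\le8\varepsilon$. Consequently
\begin{equation}\label{sumN}
\sum_{k\ge0}(2^{-k}t)^{1/4}N(2^{-k}t)\le C\varepsilon\qquad(0<t\le T).
\end{equation}
For a constant $A\ge1$ to be chosen, let $\mathcal E$ be the set of
$b\in L^2(0,T;\dot H^1)$ such that, for all $0<t\le T$,
\begin{equation}\label{E}
\|\nabla b\|_{L^\infty(I_t;L^2)}+t^{1/2}\|\nabla\partial_tb\|_{L^2(I_t;L^2)}
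+t^{1/4}\|Db\|_{L^2(I_t;\A)}\le AN(t).
\end{equation}
By lower semicontinuity and Fatou's lemma, $\mathcal E$ is closed in
$L^2(0,T;\dot H^1)$. For $b\in\mathcal E$ set
\[
g=\|\nabla b\|_\infty+\|\nabla b\|_2^4,\qquad
h=\|\nabla\partial_tb\|_2+g\|\nabla b\|_2 .
\]
Note that $\|\nabla b\|_3^2\le g$. If $A\varepsilon\le1$, summing \eqref{E} over dyadic
intervals with the help of \eqref{sumN} gives
\begin{equation}\label{small}
\|Db\|_{L^1_T(\A)}+\|\nabla b\|_{L^4_T(L^2)}+\|g\|_{L^1_T}+\|t^{1/2}g\|_{L^2_T}
+\|t^{3/4}h\|_{L^2_T}+\|t^{1/2}\nabla\partial_tb\|_{L^{4/3}_T(L^2)}\le C_0A\varepsilon .
\end{equation}
We assume from now on that $C_0A\varepsilon\le\delta_0$, where $C_0\ge1$ and
$\delta_0\le1/4$ is an absolute constant fixed below. Then $\|F-I\|_\A\le\delta_0$. The
constants $C$ below do not depend on $A$.

We next reduce the moving constraint $v\in V_{F(t)}$ to a fixed one. Let
$\mathcal Q=\nabla\Delta^{-1}\dv$. For a matrix field $\mathsf C$ with divergence free
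rows, set $\T[\mathsf C]\phi=\mathcal Q(\mathsf C^T\phi)$. Since
$\dv(\mathsf C^T\phi)=\mathsf C:D\phi$, we have
\begin{equation}\label{T}
\|\T[\mathsf C]\phi\|_s\le C_s\|\mathsf C^T\phi\|_s\quad(1<s<\infty),\qquad
\|\nabla\T[\mathsf C]\phi\|_2\le\|\mathsf C:D\phi\|_2 .
\end{equation}
By Piola's identity we may take $\T=\T[I-\cof F]$, and then
$\dv(\phi-\T\phi)=\cof F:D\phi$.

Fix $\delta_0$ so that $\T$ has norm at most $1/2$ on $L^{3/2}$, $L^2$, $L^3$ and
$\dot H^1$ whenever $\|F-I\|_\infty\le2\delta_0$. Then $\Gamma=(I-\T)^{-1}$ is bounded
on these spaces. It maps the divergence free fields of $\dot H^1$ onto $V_F$, and those
of $H^1$ onto $V_F\cap L^2$.

With dots denoting time derivatives, $\Lambda=\dot\Gamma\Gamma^{-1}$ satisfies
$\Lambda=\Gamma\dot\T$ and $\dot\Lambda=\Gamma\ddot\T+\Lambda^2$. Moreover
$|\partial_t\cof F|\le C|\nabla b|$ and
$|\partial_t^2\cof F|\le C(|\nabla\partial_tb|+|\nabla b|^2)$. So \eqref{T} and the
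embedding $\dot H^1\subset L^6$ give
\begin{equation}\label{Lam}
\begin{aligned}
\|\nabla\Lambda\phi\|_2&\le Cg\|\nabla\phi\|_2,&
\|\Lambda\phi\|_2&\le Cg^{1/2}\|\nabla\phi\|_2,\\
\|\Lambda\phi\|_{3/2}&\le C\|\nabla b\|_2\|\nabla\phi\|_2,\qquad&
\|\dot\Lambda\phi\|_{3/2}&\le Ch\|\nabla\phi\|_2 .
\end{aligned}
\end{equation}
Writing $a=a_{F(t)}$, we also have
$|\dot a(v,\phi)|\le Cg\|\nabla v\|_2\|\nabla\phi\|_2$.

\subsection{The linear theory}

\begin{proposition}\label{linear}
For every $b\in\mathcal E$, Problem \eqref{lin} has a solution satisfying \eqref{class}.
With the pressure $p$ of Proposition \ref{lag}, it obeys, for $0<t\le T$,
\[
\|\nabla v\|_{L^\infty(I_t;L^2)}+t^{1/2}\|\nabla\partial_tv\|_{L^2(I_t;L^2)}
+t^{1/4}\|(Dv,p)\|_{L^2(I_t;\A)}\le C_2N(t),
\]
where $C_2\ge1$ does not depend on $A$.
\end{proposition}

\begin{proof}
\emph{Step 1: approximation.} Let $H_n$ be the space of divergence free $L^2$ fields
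with spectrum in $\{1/n\le|\xi|\le n\}$, and let $J_n$ be the corresponding frequency
cut-off. Set $\rho_n=\rho_0+1/n$. Denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$
the scalar product and the norm of $L^2(\rho_ndy)$. We seek $v=\Gamma w$, with
$w(t)\in H_n$ and $w(0)=J_nu_0$, such that
\begin{equation}\label{gal}
\langle\partial_tv,\Gamma\psi\rangle+a(v,\Gamma\psi)=0\qquad\text{for all }\psi\in H_n .
\end{equation}
The form $\langle\Gamma\cdot,\Gamma\cdot\rangle$ is coercive on $H_n$. So \eqref{gal} is
a linear differential equation in $H_n$ with integrable coefficients. By \eqref{Lam}
these coefficients are locally absolutely continuous on $(0,T]$. Hence the solution
belongs to $W^{2,1}_{loc}((0,T];H_n)$, which justifies the computations below. Both $v$
and
\[
z=\Gamma\dot w=\partial_tv-\Lambda v
\]
are admissible test functions.

\emph{Step 2: first estimates.} Testing with $v$ gives
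$\frac12\frac d{dt}\|v\|^2+a(v,v)=0$. Testing with $z$ gives
\[
\|\partial_tv\|^2+\frac12\frac d{dt}a(v,v)
=\langle\partial_tv,\Lambda v\rangle+a(v,\Lambda v)+\frac12\dot a(v,v)
\le\frac12\|\partial_tv\|^2+Cg\,a(v,v).
\]
By \eqref{small} and Gronwall's lemma,
\begin{equation}\label{H1}
\|\nabla v(t)\|_2^2+\int_s^t\|\partial_tv\|^2\le C\|\nabla v(s)\|_2^2
\qquad(0\le s\le t\le T).
\end{equation}
Integrating in $s$ and using the energy identity, we get
$t\|\nabla v(t)\|_2^2\le C\|w(0)\|_2^2$.

These estimates hold for any initial value in $H_n$. So the solution $v_j$ with initial
value $J_n\dot\Delta_ju_0$ satisfies
$\|\nabla v_j(t)\|_2\le C\min(2^j,t^{-1/2})\|\dot\Delta_ju_0\|_2$. We sum over $j$ and
use \eqref{H1} once more:
\begin{equation}\label{first}
\sup_{t/4\le s\le t}\|\nabla v(s)\|_2^2
+\int_{t/4}^t\big(\|\partial_tv\|^2+\|z\|^2\big)\le CN(t)^2 .
\end{equation}

\emph{Step 3: the time derivative.} Differentiate \eqref{gal} in time and then choose
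$\psi=\dot w(t)$. This gives
\[
\frac12\frac d{dt}\|z\|^2+a(z,z)=
-\langle\dot\Lambda v+\Lambda\partial_tv,z\rangle-\langle\partial_tv,\Lambda z\rangle
-a(\Lambda v,z)-a(v,\Lambda z)-\dot a(v,z).
\]
We use \eqref{Lam}, the relation $\partial_tv=z+\Lambda v$, and the inequality
$\|\rho_nz\|_3\le C\|z\|^{1/2}\|\nabla z\|_2^{1/2}$. The right-hand side is then at most
\[
Ch\|\nabla v\|_2\|z\|^{1/2}\|\nabla z\|_2^{1/2}
+Cg^{1/2}\|z\|\big(\|\nabla z\|_2+g\|\nabla v\|_2\big)+Cg\|\nabla v\|_2\|\nabla z\|_2 .
\]
Young's inequality yields, for some $c>0$,
\[
\frac d{dt}\|z\|^2+c\|\nabla z\|_2^2
\le C(g+t^{-1})\|z\|^2+C(g^2+t^{1/2}h^2)\|\nabla v\|_2^2 .
\]
By \eqref{first} there is $s\in(t/4,t/2)$ with $\|z(s)\|^2\le CN(t)^2/t$. By
\eqref{small}, $\int_{t/4}^t(g^2+\tau^{1/2}h^2)\,d\tau\le C/t$. Gronwall's lemma on
$(s,t)$ gives $\int_{I_t}\|\nabla z\|_2^2\le CN(t)^2/t$. Since
$\|\nabla\partial_tv\|_2\le\|\nabla z\|_2+Cg\|\nabla v\|_2$, we conclude that
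\begin{equation}\label{second}
t^{1/2}\|\nabla\partial_tv\|_{L^2(I_t;L^2)}\le CN(t).
\end{equation}

\emph{Step 4: passage to the limit.} The bounds \eqref{first} and \eqref{second} are
uniform in $n$. Together with \eqref{sumN} they give
\[
\|v(t)-J_nu_0\|\le\int_0^t\|\partial_tv\|\le Ct^{1/4}\varepsilon .
\]
A subsequence converges weakly in $H^1_{loc}((0,T];\dot H^1)$, and $J_nu_0\to u_0$ in
$L^3$. The limit inherits all these bounds, with $\rho_0$ in place of $\rho_n$, and so
satisfies \eqref{class}. It solves \eqref{lin}, because $\bigcup H_n$ is dense among the
divergence free fields of $H^1$.

Finally, apply Proposition \ref{lag} with $f=-\rho_0\partial_tv$ and
$\lambda=\sqrt t\le R$:
\[
\|(Dv,p)\|_\A\le C\big(t^{-3/4}\|\nabla v\|_2+t^{-1/4}\|\sqrt{\rho_0}\partial_tv\|_2
+t^{1/4}\|\nabla\partial_tv\|_2\big).
\]
By \eqref{first} and \eqref{second}, the right-hand side has norm at most
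$Ct^{-1/4}N(t)$ in $L^2(I_t)$.
\end{proof}

We now fix $A=C_2$, so that $v\in\mathcal E$.

\subsection{Stability}

\begin{proposition}\label{stab}
Let $b_1\in\mathcal E$, and let $v_1$ be given by Proposition \ref{linear}, with initial
velocity $u_{0,1}=u_0$. Let $T'\le T$, and let $b_2\in L^4(0,T';\dot H^1)$ satisfy
\[
\|\nabla b_2\|_{L^1_{T'}(L^\infty)}+\|\nabla b_2\|_{L^4_{T'}(L^2)}\le2\delta_0 .
\]
Let $v_2\in L^4(0,T';\dot H^1)$ satisfy \eqref{lin} with $b=b_2$, and \eqref{class} with
initial velocity $u_{0,2}$. Then
\[
\|\nabla(v_2-v_1)\|_{L^2_{T'}(L^2)}\le
C\varepsilon\|\nabla(b_2-b_1)\|_{L^2_{T'}(L^2)}+C\|\sqrt{\rho_0}(u_{0,2}-u_{0,1})\|_2 .
\]
\end{proposition}

\begin{proof}
We may assume that the last term is finite. Write $\delta$ for the difference between
the quantities of indices $2$ and $1$. Set
\[
d=\|\nabla\delta b\|_{L^2_{T'}(L^2)},\qquad g_1=\|(Dv_1,p_1)\|_\infty .
\]
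Then $\|\delta F(t)\|_2\le t^{1/2}d$. As in \eqref{small}, we have
$\|t^{1/2}g_1\|_{L^2_T}\le C\varepsilon$. Define
\[
\eta=\Gamma_2\,\delta\T\,v_1,\qquad\zeta=\delta v-\eta,\qquad
\xi=\Gamma_1\,\delta\T\,\zeta .
\]
Since $v_1+\eta=\Gamma_2(I-\T_1)v_1$ and $\zeta-\xi=\Gamma_1(I-\T_2)\zeta$, we have
$\zeta\in V_{F_2}$ and $\zeta-\xi\in V_{F_1}$.

\emph{Estimates on $\eta$.} By \eqref{T}, $\|\nabla\eta\|_2\le C\|\delta F\|_2\,g_1$.
Also $\|\eta\|_2\le C\|\delta F\|_3\|v_1\|_6\le Ct^{1/4}$, because
$\nabla b_i\in L^2_{T'}(L^3)$. The formula
\[
\partial_t\eta=\Lambda_2\eta+\Gamma_2(\partial_t\delta\T)v_1
+\Gamma_2\,\delta\T\,\partial_tv_1
\]
gives
\[
\|\partial_t\eta\|_{3/2}\le C\Big(\|\nabla b_2\|_2\|\nabla\eta\|_2
+\big(\|\nabla\delta b\|_2+\|\nabla b_1\|_\infty\|\delta F\|_2\big)\|\nabla v_1\|_2
+\|\delta F\|_2\|\nabla\partial_tv_1\|_2\Big).
\]
Applying \eqref{small} to $b_1$ and to $v_1$, we obtain
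\begin{equation}\label{eta}
\|\nabla\eta\|_{L^2_{T'}(L^2)}+\|\partial_t\eta\|_{L^{4/3}_{T'}(L^{3/2})}
\le C\varepsilon d .
\end{equation}

\emph{Estimate on $\zeta$.} Test the equation of $v_2$ with $\zeta$ and that of $v_1$
with $\zeta-\xi$. We have $\xi\in H^1$ and
$\cof F_1:D\xi=-\delta(\cof F):D\zeta\in L^1$, so we may also use \eqref{withp} with
$\phi=\xi$. Combining the three identities gives
\[
\frac12\frac d{dt}\|\sqrt{\rho_0}\zeta\|_2^2+a_2(\zeta,\zeta)
=-\int\rho_0\,\partial_t\eta\cdot\zeta-a_2(\eta,\zeta)-(a_2-a_1)(v_1,\zeta)
+\int p_1\,\delta(\cof F):D\zeta .
\]
The chain rule is legitimate here. Indeed, locally on $(0,T']$, the function
$\sqrt{\rho_0}\zeta$ is bounded in $L^2\cap L^3$ and its derivative is integrable in
$L^2+L^{3/2}$. The right-hand side is at most
\[
C\|\partial_t\eta\|_{3/2}\|\sqrt{\rho_0}\zeta\|_2^{1/2}\|\nabla\zeta\|_2^{1/2}
+Cd\,t^{1/2}g_1\|\nabla\zeta\|_2 .
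\]
Moreover $\sqrt{\rho_0}\zeta(t)\to\sqrt{\rho_0}\,\delta u_0$ in $L^2$ as $t\to0$. We
integrate in time and use \eqref{eta}:
\[
\|\sqrt{\rho_0}\zeta\|_{L^\infty_{T'}(L^2)}+\|\nabla\zeta\|_{L^2_{T'}(L^2)}
\le C\varepsilon d+C\|\sqrt{\rho_0}\,\delta u_0\|_2 .
\]
Since $\delta v=\zeta+\eta$, the proposition follows.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Choose $\varepsilon_0$ such that $C_0A\varepsilon_0\le\delta_0$ and
$C\varepsilon_0\le1/2$, where $C$ is the constant of Proposition \ref{stab}.

\emph{Existence.} The map $b\mapsto v$ is a contraction of the complete metric space
$\mathcal E$. Its fixed point satisfies $\partial_t\det F=\cof F:Dv=0$. So $X(t)$ is a
bi-Lipschitz measure preserving map, and it is the flow of $u=v\circ X^{-1}$. By
\eqref{lin} and Proposition \ref{lag}, $u$ is a strong solution. Estimate
\eqref{mainest} follows from Proposition \ref{linear} and \eqref{sumN}.

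\emph{Uniqueness.} Let $v_1$ be this solution, and let $v_2$ come from any other strong
solution with the same data. Suppose that they coincide on $(0,\tau)$, where
$0\le\tau<T$. Then $b_2=v_2$ satisfies the hypothesis of Proposition \ref{stab} for some
$T'>\tau$, and so $v_1=v_2$ on $(0,T')$. Hence they coincide on $(0,T)$.

Since $\varepsilon(T)\to0$ as $T\to0$, there is always a local solution. Since
$\varepsilon(T)\le\|u_0\|_{\dot B^{1/2}_{2,1}}$ for all $T$, the global statement
follows as well.

\emph{The remaining assertions.} For assertion 1, use the chart $X(t)\circ\Phi_x$ at the
point $X(t,x)$. Assertion 3 is Proposition \ref{stab} with $b_i=v_i$.

For assertion 2, take $b=v$ and pass to the limit, along a diagonal subsequence, in the
pieces $v_j$ of Step 2. When $\inf\rho_0>0$, the energy identity and \eqref{H1} show
that the limits satisfy $v_j\in\mathcal C([0,T];L^2)$, $v_j(0)=\dot\Delta_ju_0$ and
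\[
\|v_j(t)\|_2+2^{-j}\|\nabla v_j(t)\|_2\le C\|\dot\Delta_ju_0\|_2 .
\]
The fields $u_j=v_j\circ X^{-1}$ have the same properties. By the interpolation
inequality \eqref{interp}, each $u_j$ is continuous with values in
$\dot B^{1/2}_{2,1}$, with norm at most $C2^{j/2}\|\dot\Delta_ju_0\|_2$. So the series
$u=\sum u_j$ converges uniformly in this space. \qed

\section{Proof of Theorem \ref{ill}}\label{S4}

We first build a perturbation of the viscosity that is small in $\mathcal B$ and
increases a given strain by a fixed factor. A Baire category argument then makes the
strain unbounded.

\subsection{Amplification of the strain}

Let $\mathbb S$ be the set of symmetric traceless matrices of Euclidean norm $1$.

\begin{lemma}\label{amp}
There are absolute constants $\delta_1,\kappa\in(0,1/4)$ with the following property.
For every $E_0\in\mathbb S$ there are functions $\chi\in\mathcal C_c^\infty$ of
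arbitrarily small norm in $\mathcal B$ such that, whenever
\[
\tfrac12\le\bar\mu\le\tfrac32,\qquad E\in\mathbb S,\quad|E-E_0|\le\delta_1,\qquad
X(0)=0,\quad\|DX-I\|_\infty\le\delta_1,
\]
every bounded matrix field $\Theta$ solving
\begin{equation}\label{cell}
\Theta=E-\bar\mu^{-1}\Pi\big((\chi\circ X^{-1})\Theta\big)
\end{equation}
satisfies $\|\Theta\|_\infty\ge1+3\kappa$.
\end{lemma}

\begin{proof}
Away from the origin, the kernel $\mathcal G$ of $\Pi$ is smooth, even and homogeneous
of degree $-3$. With $n=\xi/|\xi|$, the symbol of $\Pi$ satisfies
\[
E_0:\Pi(\xi)E_0=2\big(|E_0n|^2-(n\cdot E_0n)^2\big).
\]
This function vanishes at the eigenvectors of $E_0$ but not identically, so it is not
constant. Hence $k(x)=E_0:\mathcal G(x)E_0$ is not identically zero. By compactness,
$\int_{S^2}k^2$ is bounded below uniformly in $E_0\in\mathbb S$.

Fix a nonzero smooth radial function $\varphi\ge0$ supported in
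$\{1/2\le|y|\le2\}$. For a small $\vartheta>0$ and an integer $N\ge1$, set
\[
\chi_0(y)=-|y|^3k(y)\varphi(y),\qquad
\chi(y)=\frac\vartheta N\sum_{j=1}^N\chi_0(2^jy).
\]
Then $\|\chi\|_\infty\le C\vartheta/N$. By \eqref{lacunary},
$\|\chi\|_{\dot B^{3/p}_{p,r}}\le C_p\vartheta N^{1/r-1}$, which tends to zero as
$N\to\infty$. This is the only place where $r>1$ is used.

We may assume that $\|\Theta\|_\infty\le2$. Then $H=(\chi\circ X^{-1})\Theta$ is bounded
by $C\vartheta/N$ and supported in $\{2^{-N-2}\le|x|\le2\}$. Let
$2^{-N-2}\le\varrho\le2$, and split $H$ at $|x|=2\varrho$. For the inner part we use the
boundedness of $\Pi$ on $L^2$, and for the outer part the bound
$|\mathcal G(x)|\le C|x|^{-3}$. By \eqref{cell},
\begin{equation}\label{mean}
\varrho^{-3}\int_{|x|<\varrho}|\Theta-E|\,dx
\le\frac{C\vartheta}N\Big(1+\log\frac2\varrho\Big)\le C\vartheta .
\end{equation}
Since $H$ vanishes near the origin, $\Theta$ is continuous there, and
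\[
E_0:(\Theta(0)-E)=-\bar\mu^{-1}\int\chi(X^{-1}(x))\,E_0:\mathcal G(x)\Theta(x)\,dx .
\]
The integral involves at most $CN$ dyadic shells. By \eqref{mean}, replacing $\Theta$ by
$E_0$ changes it by at most $C\vartheta(\vartheta+\delta_1)$. Next substitute $x=X(y)$.
Since $|X(y)-y|\le\delta_1|y|$, replacing $k(X(y))\det DX$ by $k(y)$ changes it by at
most $C\vartheta\delta_1$. What remains is $-\bar\mu^{-1}\int\chi k\,dy$, which is at
least $c\vartheta$ for an absolute constant $c>0$.

As $E_0:E\ge1-\delta_1^2/2$, we find
\[
|\Theta(0)|\ge1-\delta_1^2/2+\vartheta(c-C\vartheta-C\delta_1).
\]
It suffices to take $\delta_1=\vartheta$ small enough and $\kappa=c\vartheta/6$.
\end{proof}

\subsection{The category argument}

Fix an integer $n\ge1$. A \emph{configuration} for $m\in\mathcal U$ is a triple
$(X,u,f)$ such that $X(0)=0$, $\|DX-I\|_\infty\le\delta_1$, the field $u\in\dot H^1$
solves \eqref{St} with $\mu=1+m\circ X^{-1}$, and
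\[
\|\nabla u\|_2+\|\nabla u\|_\infty+\|f\|_2+\|f\|_6\le n,\qquad
\|u\|_{L^2(\{|x|<n\})}\ge1/n .
\]
Let $\mathcal F_n$ be the set of those $m\in\mathcal U$ that admit a configuration.

Suppose that $\mu_0=1+m$ admits a strong solution with $\rho_0u_0\ne0$. For almost every
small $t$ we have $u(t)\ne0$, $\|DX(t)-I\|_\infty\le\delta_1$,
$\nabla u(t)\in L^2\cap L^\infty$ and $\rho\dot u(t)\in L^2\cap L^6$. After a
translation, this gives a configuration for some $n$. So it is enough to show that every
$\mathcal F_n$ is closed in $\mathcal U$ and has empty interior.

Let $m_k\to m$ uniformly, with configurations $(X_k,u_k,f_k)$. Along a subsequence,
$X_k$ and $u_k$ converge locally uniformly, and $\nabla u_k$ and $f_k$ converge weakly.
Since $m$ is continuous, the viscosities converge locally uniformly. The limit is
therefore a configuration for $m$, and $\mathcal F_n$ is closed.

Define
\[
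\sigma(m)=\inf\big\{\|\D(u)\|_\infty:\ (X,u,f)\text{ is a configuration for }m\big\}.
\]
Thus $\sigma(m)\le2n$ on $\mathcal F_n$, and $\sigma(m)=+\infty$ elsewhere. The
compactness just described and Korn's inequality show that $\sigma(m)>0$.

\begin{proposition}\label{step}
Every $m\in\mathcal F_n\cap\mathcal C_c^\infty$ is the limit in $\mathcal B$ of
functions $m'\in\mathcal U\cap\mathcal C_c^\infty$ with
$\sigma(m')>(1+\kappa)\sigma(m)$.
\end{proposition}

\begin{proof}
Write $\sigma=\sigma(m)$. The viscosities $1+m\circ X^{-1}$ are uniformly Lipschitz. For
such viscosities, solutions of \eqref{St} with $\nabla u$ bounded in $L^2$ and $f$
bounded in $L^2\cap L^6$ are bounded in $W^{2,6}_{loc}$. To see this, use difference
quotients to get $(\nabla u,P)\in H^1_{loc}$. Then divide the equation by $\mu$ and
apply the interior $L^6$ estimate for the Stokes system with constant coefficients.
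Consequently the pairs $(X,u)$ arising from configurations for $m$ form a compact subset
of $\mathcal C^0_{loc}\times\mathcal C^1_{loc}$.

Let $(y_i,E_i)$ be a dense sequence in $\R^3\times\mathbb S$, with distinct points
$y_i$. For every configuration there is an $i$ such that $E=\D(u)(X(y_i))$ satisfies
\begin{equation}\label{match}
|E|>(1-\kappa)\sigma,\qquad\Big|\frac E{|E|}-E_i\Big|<\delta_1 .
\end{equation}
These conditions are open, so finitely many indices $i\le k$ suffice. Let $\chi_i$ be
given by Lemma \ref{amp} for $E_i$. For dyadic $s$, set
\[
m_s=m+\sum_{i\le k}\chi_i\Big(\frac{\cdot-y_i}s\Big).
\]
The norm of $\mathcal B$ is invariant under translations and dyadic dilations. By the
choice of the $\chi_i$, we can thus make $m_s$ as close to $m$ as we wish, uniformly in
$s$. We claim that $\sigma(m_s)>(1+\kappa)\sigma$ for small $s$.

Otherwise there are a sequence $s\to0$ and configurations $(X_s,u_s,f_s)$ for $m_s$ with
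\[
\limsup\|\D(u_s)\|_\infty\le(1+\kappa)\sigma .
\]
Let $w_s\in\dot H^1$ solve \eqref{St} with viscosity $1+m\circ X_s^{-1}$ and force
$\dv\big(((m_s-m)\circ X_s^{-1})\D(u_s)\big)$. The energy estimate gives
$\|\nabla w_s\|_2\le Cs^{3/2}$, with $C$ independent of $s$.

The difference $\tilde u_s=u_s-w_s$ solves \eqref{St} with the same Lipschitz viscosity
and with force $f_s$. So, along a subsequence, $(X_s,u_s,f_s)$ converges to a
configuration $(X,u,f)$ for $m$, and $\tilde u_s\to u$ in $\mathcal C^1_{loc}$. Choose
$i\le k$ such that \eqref{match} holds for this configuration.

We now magnify by the factor $1/s$ around $x_s=X_s(y_i)$, and extract once more.
\begin{itemize}
\item The maps $(X_s(y_i+s\,\cdot)-x_s)/s$ converge locally uniformly to a map $\hat X$
with $\hat X(0)=0$ and $\|D\hat X-I\|_\infty\le\delta_1$.
\item The rescaled viscosities converge locally uniformly to
$\bar\mu+\chi_i\circ\hat X^{-1}$, where $\bar\mu=1+m(y_i)$.
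\item The rescaled forces $sf_s(x_s+s\,\cdot)$ have $L^6$ norm at most $ns^{1/2}$.
\item The fields $w_s(x_s+s\,\cdot)/s$ are bounded in $\dot H^1$, and converge weakly to
a divergence free field $\hat w$.
\end{itemize}
Hence $\D(u_s)(x_s+s\,\cdot)$ converges weakly to $\Theta=E+\D(\hat w)$, and
$\|\Theta\|_\infty\le(1+\kappa)\sigma$. Passing to the limit in the equation gives
\[
\Pi\big(\bar\mu\D(\hat w)+(\chi_i\circ\hat X^{-1})\Theta\big)=0 .
\]
This is \eqref{cell} for $\Theta/|E|$. Lemma \ref{amp} yields
\[
\|\Theta\|_\infty\ge(1+3\kappa)|E|>(1+3\kappa)(1-\kappa)\sigma\ge(1+\kappa)\sigma,
\]
a contradiction.
\end{proof}

Start from any $m\in\mathcal F_n\cap\mathcal C_c^\infty$. Since $\sigma(m)>0$ and
$\sigma\le2n$ on $\mathcal F_n$, finitely many applications of Proposition \ref{step}
lead out of $\mathcal F_n$, to a point as close to $m$ as we like. As
$\mathcal C_c^\infty$ is dense in $\mathcal B$, the set $\mathcal F_n$ has empty
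interior. Baire's theorem completes the proof of Theorem \ref{ill}. \qed

\section{Appendix}

\subsection{Besov spaces}

We refer to \cite{BCD} for the homogeneous dyadic blocks $\dot\Delta_j$, the norms
\[
\|f\|_{\dot B^s_{p,r}}=\big\|(2^{js}\|\dot\Delta_jf\|_p)_j\big\|_{\ell^r},
\]
Bernstein's inequalities, and the action of smooth functions on Besov spaces. We have
used the embedding $\dot B^{1/2}_{2,1}\subset L^3$ and the inequality
\begin{equation}\label{interp}
\|f\|_{\dot B^{1/2}_{2,1}}\le C\|f\|_2^{1/2}\|\nabla f\|_2^{1/2}.
\end{equation}
For $\chi_0\in\mathcal C_c^\infty$, the sequence $d_l=2^{3l/p}\|\dot\Delta_l\chi_0\|_p$
is summable, and $2^{3l/p}\|\dot\Delta_l(\chi_0(2^j\cdot))\|_p=d_{l-j}$. Young's
inequality for series gives
\begin{equation}\label{lacunary}
\Big\|\sum_{j=1}^N\chi_0(2^j\cdot)\Big\|_{\dot B^{3/p}_{p,r}}
\le N^{1/r}\|\chi_0\|_{\dot B^{3/p}_{p,1}} .
\end{equation}

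\subsection{Examples of layered viscosities}

(a) Take $\Phi_x(z)=x+z$. The Dini case is immediate. Let $f\in\dot B^{d/p}_{p,1}(\R^d)$,
and set $c_l=2^{ld/p}\|\dot\Delta_lf\|_p$ and $q=\max(p,2)$. By Bernstein's
inequalities, the $L^2$ mean oscillation of $\dot\Delta_lf$ on any cube of side $2r$ is
at most
\[
Cc_l\min\big(2^lr,\ (2^lr)^{-d/q}\big).
\]
Sum over $l$ and over dyadic $r$. The mean oscillations of $f$ on concentric dyadic
cubes then add up to at most $C\|f\|_{\dot B^{d/p}_{p,1}}$. We apply this with $d=3$.

(b) Take $\Phi_x(z)=\big(x'+z',\ x_3+z_3+\phi(x'+z')-\phi(x')\big)$. This is a chart,
because $\nabla\phi$ is bounded. The function $\mu_0\circ\Phi_x$ depends only on $z_3$.
The sum $\Sigma_\infty(D\Phi_x)$ is bounded by the computation in (a), with $d=2$ and
$f=\nabla\phi$.

(c) We follow the geometric observation of \cite{LV}. Let $y$ be a point of the union of
the boundaries that is closest to $x$. Let $\Phi_x$ be a rigid motion that sends $0$ to
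$x$ and the direction $e_3$ to the normal at $y$.

Suppose that $r$ is small and that one of the boundaries meets $\Phi_x(Q_r)$ at a point
$y'$. Then $|y-y'|\le Cr$, and the normal lines at $y$ and $y'$ make an angle at most
$Cr^{\gamma/(1+\gamma)}$. If $y$ and $y'$ lie on the same boundary, this follows from
its regularity. Otherwise, a larger angle would force the two boundaries to cross within
distance $Cr^{1/(1+\gamma)}$, which is impossible for disjoint domains.

So, inside $Q_r$, each boundary lies in a horizontal slab of thickness
$Cr^{1+\gamma/(1+\gamma)}$. Outside these slabs $\mu_0\circ\Phi_x$ depends only on
$z_3$. Hence $\omega(\mu_0\circ\Phi_x,r)\le Cr^{\gamma/(2+2\gamma)}$ for small $r$.
Since the domains are bounded, we also have $\omega(\mu_0\circ\Phi_x,r)\le Cr^{-3/2}$
for all $r$. Both bounds are uniform in $x$, and the dyadic sum converges.

\begin{thebibliography}{99}\small
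\bibitem{Abidi} H. Abidi, \'Equation de Navier--Stokes avec densit\'e et viscosit\'e
variables dans l'espace critique, \emph{Rev. Mat. Iberoam.} 23 (2007).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier Analysis and Nonlinear
Partial Differential Equations}, Springer, 2011.
\bibitem{Burtea} C. Burtea, Optimal well-posedness for the inhomogeneous incompressible
Navier--Stokes system with general viscosity, arXiv:1608.02378.
\bibitem{CKV} M. Chipot, D. Kinderlehrer, G. Vergara-Caffarelli, Smoothness of linear
laminates, \emph{Arch. Ration. Mech. Anal.} 96 (1986).
\bibitem{CD} J. Choi, H. Dong, Gradient estimates for Stokes systems with Dini mean
oscillation coefficients, arXiv:1803.05560.
\bibitem{CDX} J. Choi, H. Dong, L. Xu, Gradient estimates for Stokes and Navier--Stokes
systems with piecewise DMO coefficients, arXiv:2105.05429.
\bibitem{Dan} R. Danchin, Density-dependent incompressible viscous fluids in critical
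spaces, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 133 (2003).
\bibitem{DM1} R. Danchin, P. B. Mucha, A Lagrangian approach for the incompressible
Navier--Stokes equations with variable density, \emph{Comm. Pure Appl. Math.} 65 (2012).
\bibitem{DM2} R. Danchin, P. B. Mucha, The incompressible Navier--Stokes equations in
vacuum, \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{DW} R. Danchin, S. Wang, Global unique solutions for the inhomogeneous
Navier--Stokes equation with only bounded density, in critical regularity spaces,
arXiv:2201.11011.
\bibitem{Den} I. V. Denisova, Global solvability of a problem on two fluid motion without
surface tension, \emph{Zap. Nauchn. Sem. POMI} 348 (2007).
\bibitem{DK} H. Dong, D. Kim, $L_q$-estimates for stationary Stokes system with
coefficients measurable in one direction, arXiv:1604.02690.
\bibitem{GG} F. Gancedo, E. Garc\'ia-Ju\'arez, Global regularity of 2D Navier--Stokes
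free boundary with small viscosity contrast, \emph{Ann. Inst. H. Poincar\'e C} 40 (2023).
\bibitem{HLL} C. He, J. Li, B. L\"u, Global well-posedness and exponential stability of
3D Navier--Stokes equations with density-dependent viscosity and vacuum in unbounded
domains, \emph{Arch. Ration. Mech. Anal.} 239 (2021).
\bibitem{Hoff} D. Hoff, Global solutions of the Navier--Stokes equations for
multidimensional compressible flow with discontinuous initial data,
\emph{J. Differential Equations} 120 (1995).
\bibitem{JMV} T. Jin, V. Maz'ya, J. Van Schaftingen, Pathological solutions to elliptic
problems in divergence form with continuous coefficients, \emph{C. R. Math.} 347 (2009).
\bibitem{LV} Y. Y. Li, M. Vogelius, Gradient estimates for solutions to divergence form
elliptic equations with discontinuous coefficients, \emph{Arch. Ration. Mech. Anal.} 153
(2000).
\bibitem{LZ} X. Liao, R. Zimmermann, Global-in-time well-posedness for the
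two-dimensional incompressible Navier--Stokes equations with freely transported
viscosity coefficient, arXiv:2409.06517.
\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 1},
Oxford University Press, 1996.
\bibitem{Meyers} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second
order elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
\bibitem{NW} D. Niu, L. Wang, Global well-posedness of 3D inhomogenous incompressible
Navier--Stokes equations with density-dependent viscosity, arXiv:2401.13265.
\bibitem{PZ} M. Paicu, P. Zhang, Striated regularity of 2-D inhomogeneous incompressible
Navier--Stokes system with variable viscosity, arXiv:1711.04490.
\bibitem{PW} Y. Peng, H. Wang, On regularity and stability results of global weak
solutions to two-dimensional Navier--Stokes equations with density-dependent viscosity
and vacuum, arXiv:2611.12759.
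\bibitem{SSZ} H. Saito, Y. Shibata, X. Zhang, Some free boundary problem for two-phase
inhomogeneous incompressible flows, \emph{SIAM J. Math. Anal.} 52 (2020).
\bibitem{SV} S. \v{S}kondri\'c, A. Violini, On Lions' density patch problem at a critical
level of regularity, arXiv:2604.16017.
\bibitem{Zhang} P. Zhang, Global Fujita--Kato solution of 3-D inhomogeneous
incompressible Navier--Stokes system, \emph{Adv. Math.} 363 (2020).
\end{thebibliography}
\end{document}
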